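\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\newcommand{\R}{\mathbb R}
\newcommand{\mS}{\mathbb S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cN}{\mathcal N}
\newcommand{\cU}{\mathcal U}
\newcommand{\cR}{\mathcal R}
\newcommand{\ve}{\mathbf e}
\newcommand{\ka}{\kappa}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\allowdisplaybreaks

\begin{document}

\title[Curvature equations without monotonicity]{The prescribed $\sigma_k$ curvature equation without the monotonicity condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

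\begin{abstract}
We study the equation $\sigma_k(\ka)=f(x)$, $2\le k\le n-1$, for closed hypersurfaces in $\R^{n+1}$. Caffarelli-Nirenberg-Spruck solved it under a barrier condition and a radial monotonicity condition on $f$. We prove that the barrier condition alone gives a smooth, embedded, $k$-convex solution if $n-k\le4$, or if $n-k=5$ and $k\ge7$. We also prove that this is false whenever $n-k\ge6$. Thus for $n\ge12$ barriers suffice exactly when $k\ge n-5$. The solutions need not be radial graphs. In place of a gradient estimate we use the stability of approximating hypersurfaces in $\R^{n+2}$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
The subject of this paper is the existence of closed hypersurfaces $M\subset\R^{n+1}$ satisfying
\begin{equation}\label{eq}
\sigma_k(\ka(x))=f(x)\quad\forall x\in M.
\end{equation}
Here $f>0$ is given on a region of $\R^{n+1}$, $\ka=(\ka_1,\dots,\ka_n)$ are the principal curvatures for the outer normal $\nu$, and
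$$\sigma_k(\ka)=\sum_{i_1<\dots<i_k}\ka_{i_1}\cdots\ka_{i_k},\qquad\sigma_0=1.$$
The equation is elliptic on \emph{$k$-convex} hypersurfaces, that is, when $\ka$ lies in the cone $\Gamma_k=\{\sigma_1>0,\dots,\sigma_k>0\}$. The question of which functions can be prescribed appears in Yau's list \cite[Problem 59]{Yau}. The classical theory rests on two assumptions.

\begin{assumption}[Barriers]\label{a1}
The function $f$ is smooth and positive on $\{r_1\le|x|\le r_2\}$, where $0<r_1<r_2$, and
$$|x|^kf(x)\ge\binom nk\ \text{ for }|x|=r_1,\qquad |x|^kf(x)\le\binom nk\ \text{ for }|x|=r_2.$$
\end{assumption}

\begin{assumption}[Monotonicity]\label{a2}
The function $|x|^kf(x)$ is nonincreasing along every ray from the origin.
\end{assumption}

\begin{theorem}[Caffarelli-Nirenberg-Spruck \cite{CNS}]\label{tCNS}
Let $2\le k\le n$. Under Assumptions \ref{a1} and \ref{a2}, equation \eqref{eq} has a smooth $k$-convex solution in $\{r_1\le|x|\le r_2\}$ which is a radial graph over $\mS^n$.
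\end{theorem}

For $k=1$ see Treibergs-Wei \cite{TW}. Much of the later work lets $f$ depend on $\nu$ and concentrates on the $C^2$-estimate. Guan-Li-Li \cite{GLL} treated curvature measures. Guan-Ren-Wang \cite{GRW} treated convex solutions and the case $k=2$. Recently Yan \cite{Yan} and Yang \cite{Yang} reached the ranges $2k\ge n$ and $2k>n$. Ding-Li \cite{DL} obtained solutions by a flow, under any one of six conditions that yield the $C^1$-estimate. For non-convex solutions all these results need a positive lower bound for the support function $\la x,\nu\ra$. When $f=f(x)$, that bound comes from Assumption \ref{a2}.

Assumption \ref{a1} only provides an ordered pair of barriers, whereas Assumption \ref{a2} restricts $f$ at every point. Can the second be dropped? The answer is known at the two ends of the range of $k$. For $k=n$ it is yes, because convexity gives the gradient estimate; see Delano\"e \cite{De} and Gerhardt \cite{Ge1}. For $k=1$ it is yes if $n\le6$, by the regularity theory of almost minimizing boundaries; see \cite{Ge2,Ei}. To the best of our knowledge it was not known for any $2\le k\le n-1$, not even for the scalar curvature in $\R^4$. We show that the answer is governed by $n-k$.

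By a \emph{solution between the barriers} we mean a closed, connected, embedded, $k$-convex $C^2$ hypersurface $M=\partial\Omega$ which satisfies \eqref{eq} and $B_{r_1}\subset\Omega\subset B_{r_2}$.

\begin{theorem}\label{t1}
Let $2\le k\le n-1$, and suppose that
\begin{equation}\label{dim}
n-k\le4,\qquad\text{or}\qquad n-k=5\ \text{ and }\ k\ge7.
\end{equation}
If $f$ satisfies Assumption \ref{a1}, then \eqref{eq} has a smooth solution between the barriers.
\end{theorem}

\textbf{Remark:} For every $2\le k\le n-1$ there is an $f$ whose only solution between the barriers is not a radial graph about the origin; see the end of Section 7. So Theorem \ref{t1} cannot follow from a better gradient estimate.

\begin{theorem}\label{t2}
Let $k\ge2$ and $n-k\ge6$. There is an $f$ satisfying Assumption \ref{a1}, with strict inequalities, for which \eqref{eq} has no solution between the barriers.
\end{theorem}

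\begin{corollary}
Let $2\le k\le n-1$, and let $n\le6$ or $n\ge12$. Then \eqref{eq} has a solution between the barriers for every $f$ satisfying Assumption \ref{a1} if and only if $k\ge n-5$.
\end{corollary}

\textbf{Remark:} The two theorems leave exactly five pairs undecided, namely $(n,k)=(k+5,k)$ with $2\le k\le6$. We do not determine the topology of the solution, and we do not treat right-hand sides depending on $\nu$.

Let us describe the proof and the origin of its ingredients. Any $f$ is the restriction to a hyperplane of a function on $\R^{n+2}$ which satisfies Assumption \ref{a2}. We stretch the new direction and apply Theorem \ref{tCNS} in $\R^{n+2}$. This gives long stable hypersurfaces, and suitable pieces of them converge to a cylinder. Adding a dimension in this way is modelled on the use of Jang's equation by Andersson-Metzger \cite{AM} and Eichmair \cite{Ei}.

The main work is to show that the cylinder is smooth, although the linearized operator is not uniformly elliptic. First, we apply the integral method of Schoen-Simon-Yau \cite{SSY} to the curvature of the largest inscribed ball. The differential inequality for this quantity is adapted from Andrews-Langford-McCoy \cite{ALM}, Brendle \cite{Br} and Brendle-Hung \cite{BH}. Second, we deduce from the resulting $L^p$ bound that the limit normals at each point lie in finitely many $k$-dimensional subspaces. This step uses Morse theory for distance functions, in the spirit of Motzkin's characterization of convex sets by nearest points. Third, the Gauss map is nondegenerate in $k$ directions, which is one more than the dimension of that set of normals. This yields an auxiliary function that replaces the support function.

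The number $n-k=6$ is the known threshold for the stability of cones with $\sigma_k=0$; see Simons \cite{Si}, Barbosa-do Carmo \cite{BdC} and Barros-Sousa \cite{BS}. For Theorem \ref{t2} we construct explicit barriers on both sides of such a cone, as De Philippis-Paolini \cite{DP} did for the Simons cone.

Section 2 collects notation and algebraic facts. The approximating hypersurfaces are constructed in Section 3, and their $L^p$ estimates are proved in Section 4. Section 5 studies the limit domain. Theorem \ref{t1} is proved in Section 6, and Theorem \ref{t2} in Section 7.

\section{Preliminary}
Put $N=n+1$. Let $M\subset\R^{N+1}$ be a $k$-convex hypersurface with position vector $X$, second fundamental form $h$ and $\sigma_k=g$. We use a principal frame $e_1,\dots,e_N$ with $\ka_1\ge\dots\ge\ka_N$, and set
$$T^{ij}=\frac{\partial\sigma_k}{\partial h_{ij}},\qquad\cT=\sum_iT^{ii},\qquad V=\sum_iT^{ii}\ka_i^2,\qquad W=\cT\ka_k^2.$$
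Then $\cT=(N-k+1)\sigma_{k-1}\ge cg^{(k-1)/k}$, $\sum T^{ii}\ka_i=kg$ and $V=\sigma_1\sigma_k-(k+1)\sigma_{k+1}$. The tensor $T$ is positive definite and divergence free. We write $L=T^{ij}\nabla_i\nabla_j=\dv(T\nabla)$ and $|\nabla\phi|_T^2=T^{ij}\phi_i\phi_j$. With $u=\la X,\nu\ra$, the Gauss, Weingarten and Codazzi formulas give
\begin{equation}\label{LX}
LX=-kg\nu,\qquad L\nu=\nabla g-V\nu,\qquad Lu=kg+\la\nabla g,X\ra-Vu.
\end{equation}

The function $\sigma_k^{1/k}$ is concave and increasing on the matrices with eigenvalues in $\Gamma_k$. If $\ka\in\Gamma_k$, deleting one entry gives a vector in $\Gamma_{k-1}$. We often use the following \emph{comparison principle}: if a $C^2$ domain touches a $k$-convex domain from inside, then at the contact point its curvatures lie in $\Gamma_k$ and its $\sigma_k$ is at least as large.

\begin{lemma}\label{lalg}
For $\ka\in\Gamma_k$ the following hold, with positive constants depending only on $N$ and $k$.
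\begin{enumerate}
\item[(i)] $|\ka_i|\le N\ka_k$ for $i\ge k$; $\ -\ka_N\le\frac{N-k}k\ka_1$; and $\ka_1\cdots\ka_l\le\sigma_l$ for $l<k$.
\item[(ii)] $T^{ii}\ge c\cT$ for $i\ge k$.
\item[(iii)] $T^{ii}\ka_i^2\ge c_0W$ for $i\le k$.
\item[(iv)] $V\le(k-1)\sigma_k\ka_1+C_0W$.
\end{enumerate}
\end{lemma}

\begin{proof}
Deleting the largest entries one at a time gives $\ka_k+\dots+\ka_N>0$ and $\sigma_l\ge\ka_1\cdots\ka_l$. The remaining part of (i) follows from $\sigma_k(\ka_1,\dots,\ka_1,\ka_N)>0$. Part (ii) is the inequality of Lin-Trudinger \cite{LT}, and it gives (iii) for $i=k$.

Let $i<k$, and let $a,b,d$ be $\sigma_{k-2},\sigma_{k-1},\sigma_k$ of the entries other than $\ka_i,\ka_k$. Then $a>0$, $T^{ii}=a\ka_k+b$ and $T^{kk}=a\ka_i+b$. By Newton's inequality,
$$T^{ii}T^{kk}=a\sigma_k+b^2-ad\ge b^2/k.$$
We may assume $T^{ii}\le T^{kk}/2$, so that $a\ka_i\ge T^{kk}/2$. If $b\ge-a\ka_k/2$, then $T^{ii}\ge T^{kk}\ka_k/(4\ka_i)$. Otherwise the displayed inequality gives $T^{ii}\ge T^{kk}\ka_k^2/(16k\ka_i^2)$. This proves (iii).

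Finally, (i) gives $\sigma_1\le(k-1)\ka_1+N\ka_k$, $\sigma_k\le C\cT\ka_k$ and $|\sigma_{k+1}|\le CW$. These imply (iv).
\end{proof}

A semiconvex function is twice differentiable almost everywhere, and the singular part of its Hessian is nonnegative. So an almost everywhere lower bound for $L\phi$, with $\phi$ semiconvex, also holds in the sense of distributions. Convergence of closed sets always means local Hausdorff (Kuratowski) convergence.

\section{The approximating hypersurfaces}
In Sections 3--6 we assume the hypotheses of Theorem \ref{t1}. We may suppose that neither of the two spheres solves \eqref{eq}.

We first make the barriers strict. On either sphere put $E=|f-\sigma_k|\not\equiv0$. Move the sphere into the annulus by a normal distance $\eps\phi$. The barrier inequality then reads
$$E+\eps(c\Delta\phi+b\phi)+O(\eps^2)\ge0,$$
with a constant $c>0$ and a smooth function $b$. Fix $A>\max|b|$ and solve $(A-c\Delta)\phi=E$. Then $\phi>0$, and $c\Delta\phi+b\phi>0$ on $\{E=0\}$. So the inequality is strict for small $\eps$. We obtain smooth uniformly convex domains $B_{r_1}\subset D_1\Subset D_2\subset B_{r_2}$ with $f>\sigma_k$ on $\partial D_1$ and $f<\sigma_k$ on $\partial D_2$.

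Put $r=\frac14\min\{1,r_1\}$, and fix $\tau_0>0$ with $\tau_0\overline D_1\subset B_{r/2}$. Using a partition of unity, extend $f|_{\overline D_2\setminus D_1}$ to a smooth positive function on $\R^{n+1}$, still called $f$, with
\begin{equation}\label{ext}
f>\sigma_k\ \text{ on }\partial(\tau D_1),\ \tau_0\le\tau\le1;\qquad f<\sigma_k\ \text{ on }\partial(\tau D_2),\ \tau\ge1.
\end{equation}
We can also arrange that $f>\binom Nk(3/r)^k$ on $\overline B_{2r}$, and that $f=\eps(1+|x|^2)^{-k/2}$ for large $|x|$, with a small $\eps>0$. It suffices to find a solution for this function which bounds a domain between $D_1$ and $D_2$.

For $Y=(x,s)\in(\R^{n+1}\times\R)\setminus\{0\}$ define
$$\Phi(Y)=\zeta(|Y|)\cdot\begin{cases}s^{-k}f(x/s),&s>0,\\ \eps|Y|^{-k},&s\le0.\end{cases}$$
Here $\zeta$ is smooth, positive and nonincreasing, equals $1$ on $[1,4+4r_2]$, and tends to $0$ at infinity. We take $\zeta(3/4)$ so large that $|Y|^k\Phi>\binom Nkr^{-k}$ for $|Y|\le3/4$. Then $\Phi$ is smooth, $|Y|^k\Phi$ is nonincreasing along rays, and
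\begin{equation}\label{axis}
\Phi>\tbinom Nkr^{-k}\quad\text{for }|x|\le r,\ -\tfrac12\le s\le3.
\end{equation}

Write $X=(x,z)\in\R^{N+1}$ and $\ve=(0,1)$. For $R\ge1$ put $g(X)=\Phi(x,z/R)$. This function satisfies Assumptions \ref{a1} and \ref{a2} in $\R^{N+1}$, with inner radius $3/4$ and a large outer radius. Theorem \ref{tCNS} gives a smooth $k$-convex radial graph $M_R=\partial\Omega_R$ with $\sigma_k=g$. From now on, constants are independent of $R$.

\begin{lemma}\label{lC0}
We have
$$\{|x|\le r,\ -R/4\le z\le5R/2\}\subset\Omega_R\subset\{|x|\le C,\ |z|\le CR\}.$$
\end{lemma}

\begin{proof}
Slide a ball of radius $r$ along the $z$-axis, starting at the origin. By \eqref{axis} and the comparison principle it cannot touch $M_R$ in the stated range. Next, put $Y=(x,z/R)$. At a maximum point of $|Y|$ on $M_R$, the hypersurface touches from inside an ellipsoid which has $n$ principal curvatures at least $1/|Y|$. There $|Y|^k\Phi\ge\binom nk$, so $|Y|\le C$.
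\end{proof}

In particular $r\le|Y|\le C$ on $M_R$. After changing $\Phi$ on $\{|Y|<r/2\}$ we may therefore assume that $g\ge c>0$ and $\|g\|_{C^2}\le C$ on the convex hull of $M_R$.

\begin{lemma}\label{lstab}
For Lipschitz functions $\phi$ on $M_R$, points $X\notin\Omega_R$ and $\rho>0$,
\begin{gather}
\int_{M_R}V\phi^2\le\int_{M_R}\big(|\nabla\phi|_T^2+C\phi^2\big),\label{stab}\\
|B_\rho(X)\setminus\Omega_R|\ge c\rho^{N+1},\label{dens}\\
\int_{M_R}\sigma_l\le CR\quad(0\le l\le k).\label{area}
\end{gather}
Moreover,
\begin{equation}\label{Lx}
L\big(\tfrac12|x|^2\big)\ge c\cT-C.
\end{equation}
\end{lemma}

\begin{proof}
Since $kg+\la Dg,X\ra\le0$ on $M_R$ and $u>0$, \eqref{LX} gives $Lu+Vu\le Cu$. Multiplying by $\phi^2/u$ and integrating by parts proves \eqref{stab}.

Extend $\nu$ to a unit vector field which is constant along rays. Its divergence is the mean curvature of the dilates of $M_R$, which is positive. The divergence theorem between $M_R$ and the boundary of the cylinder in Lemma \ref{lC0} gives $|M_R|\le CR$. Applied to $B_\rho(X)\setminus\Omega_R$, whose volume we call $v(\rho)$, it gives $|M_R\cap B_\rho(X)|\le v'(\rho)$ for almost every $\rho$. The isoperimetric inequality now yields $v^{N/(N+1)}\le Cv'$, and \eqref{dens} follows.

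For $1\le l\le k$ let $\sigma_l^{ij}=\partial\sigma_l/\partial h_{ij}$. Lemma \ref{lalg}(ii), with $l$ in place of $k$ and $i=N-1,N$, gives
$$\sigma_l^{ij}\nabla_i\nabla_j\big(\tfrac12|x|^2\big)=\sum_i\sigma_l^{ii}\big(1-\la e_i,\ve\ra^2\big)-l\sigma_l\la(x,0),\nu\ra\ge c\sigma_{l-1}-C\sigma_l.$$
The case $l=k$ is \eqref{Lx}. Integration gives $\int\sigma_{l-1}\le C\int\sigma_l$, and hence \eqref{area}.
\end{proof}

\section{The $L^p$ estimates}
For $X\in M_R$ let
$$\mu(X)=\sup_{X'\in M_R\setminus\{X\}}\frac{2\la X-X',\nu(X)\ra}{|X-X'|^2}.$$
Then $1/\mu$ is the radius of the largest ball in $\Omega_R$ tangent to $M_R$ at $X$. Hence $\mu\ge\ka_1$ and $\mu\ge c$. For $X'=\exp_X(tv)$ with $|v|=1$, the quotient is smooth in $(X,v,t)$ and equals $h(v,v)$ at $t=0$. So $\mu$ is locally the supremum of a $C^2$-bounded family, and is semiconvex.

\begin{lemma}\label{lmu}
At almost every point, $\nabla_i\mu=0$ whenever $\ka_i=\mu$, and
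\begin{equation}\label{Lmu}
L\mu\ge-V\mu+kg\mu^2-C\mu+2\sum_{\ka_i<\mu}\frac{T^{ii}(\nabla_i\mu)^2}{\mu-\ka_i}.
\end{equation}
\end{lemma}

\begin{proof}
It suffices to prove the assertions at $X$ for a smooth function $\phi$ which touches $\mu$ from above at $X$.

Case 1: $\mu>\ka_1$ at $X$. The function
$$Z=\tfrac12\phi(X)|X-X'|^2-\la X-X',\nu(X)\ra\ge0$$
vanishes at a pair with $X'\ne X$. Put $w=X-X'$, $d=|w|$ and $w_i=\la w,e_i\ra$. Then $\la w,\nu\ra=\mu d^2/2$ and $\nu(X')=\nu-\mu w$. At $X'$ we use the reflected frame $e_i'=e_i-2w_iw/d^2$ and write $h'$ for the second fundamental form. Primes on indices denote derivatives in $X'$.

The condition $Z_i=0$ reads $\phi_i=-2(\mu-\ka_i)w_i/d^2$. Using it, we compute
\begin{gather*}
Z_{ii}=\tfrac{d^2}2\Big(\phi_{ii}-\mu^2\ka_i+\mu\ka_i^2-\frac{2\phi_i^2}{\mu-\ka_i}\Big)+\mu-\ka_i-\la w,\nabla h_{ii}\ra,\\
Z_{ii'}=-(\mu-\ka_i),\qquad Z_{i'i'}=\mu-h'_{ii}.
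\end{gather*}
Since $\sum T^{ii}(Z_{ii}+2Z_{ii'}+Z_{i'i'})\ge0$, we get
$$\tfrac{d^2}2\Big(L\phi-kg\mu^2+V\mu-2\sum_i\frac{T^{ii}\phi_i^2}{\mu-\ka_i}\Big)\ge\sum_iT^{ii}(h'_{ii}-\ka_i)+\la w,\nabla g\ra.$$
Put $G=g^{1/k}$. By concavity, the right side is at least
$$kG^{k-1}\big(G(X')-G(X)+\la w,DG\ra-\la w,\nu\ra\la DG,\nu\ra\big)\ge-C(1+\mu)d^2.$$
This proves \eqref{Lmu}.

Case 2: $\mu=\ka_1$ at $X$. Suppose $\ka_i=\mu$. Then $\nabla\phi=\nabla h_{ii}$, because $\phi\ge\ka_1$ nearby. Also
$$0\le Z(X,\exp_X(te_i))=-\tfrac16t^3\nabla_ih_{ii}+O(t^4).$$
Hence $\phi_i=0$. The second variation of the largest eigenvalue (\cite[Lemma 5]{BCD}, applied to $-h$) and the commutation formula give
$$\phi_{ii}\ge\nabla_1\nabla_1h_{ii}+\mu^2\ka_i-\mu\ka_i^2+2\sum_{\ka_l<\mu}\frac{(\nabla_ih_{1l})^2}{\mu-\ka_l}.$$
Differentiating $\sigma_k=g$ twice and using concavity, we find
$$\sum_iT^{ii}\nabla_1\nabla_1h_{ii}\ge-C\mu+2\sum_{\ka_l<\mu}\frac{T^{ll}-T^{11}}{\mu-\ka_l}(\nabla_1h_{1l})^2.$$
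Since $\nabla_1h_{1l}=\phi_l$, these two inequalities imply \eqref{Lmu}.
\end{proof}

By \eqref{dim} we can fix a number $p$ with
\begin{equation}\label{p}
\max\{2,n-k-1\}<p<2+2\sqrt{2k/N}.
\end{equation}
This is the only use of \eqref{dim}.

\begin{lemma}\label{lLp}
$\displaystyle\int_{M_R}(V+\cT)\mu^p\le CR$.
\end{lemma}

\begin{proof}
By Lemma \ref{lalg}(i), $\mu-\ka_i\le N\mu/k$. So the last term in \eqref{Lmu} is at least $\frac{2k}N|\nabla\mu|_T^2/\mu$. Multiply \eqref{Lmu} by $\mu^{p-1}$ and integrate. With $\phi=\mu^{p/2}$ we obtain
$$\int V\phi^2\ge\frac4{p^2}\Big(p-1+\frac{2k}N\Big)\int|\nabla\phi|_T^2+\int(kg\mu-C)\phi^2.$$
The first coefficient on the right exceeds $1$ by \eqref{p}. For any constant $C$ there is a $C'$ with $(kg\mu-C)\phi^2\ge\phi^2-C'$. Therefore \eqref{stab} and \eqref{area} give
$$\int\big(|\nabla\phi|_T^2+\phi^2\big)\le CR,\qquad\int V\phi^2\le CR.$$
Finally, multiplying \eqref{Lx} by $\phi^2$ gives $c\int\cT\phi^2\le C\int\phi^2+C\int\sqrt\cT\,\phi|\nabla\phi|_T$. The Cauchy-Schwarz inequality completes the proof.
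\end{proof}

\section{The limit domain and its normal vectors}
Take $R=j^2$ with $j$ an integer, and write $M_j,\Omega_j$. For $R\le z\le2R$ the sets $D(z)=\{y:(zy/R,z)\in\Omega_j\}$ are uniformly bounded. They decrease with $z$, because $\Omega_j$ is star-shaped. Cut $[R,2R]$ into $j$ intervals of length $j$. One of them, with midpoint $z_j$, satisfies both
\begin{gather}
\int_{M_j\cap\{|z-z_j|\le j/2\}}\Big((V+\cT)\mu^p+\sum_{l<k}\sigma_l\Big)\le Cj,\label{slab}\\
|D(z_j-j/2)\setminus D(z_j+j/2)|\le C/j.\label{drop}
\end{gather}
We now use the coordinates $(x,t)$ with $t=z-z_j$, and call $\{|t|\le j/2\}$ the slab. Along a subsequence, $z_j/R\to s_0\in[1,2]$, and the sets $\Omega_j^c\cap\{t=0\}$ converge to a closed set $F\subset\R^{n+1}$. The open set $O=\R^{n+1}\setminus F$ is bounded and contains $B_r$. On the part of $M_j$ in the slab, $g$ converges uniformly to $f_0=\Phi(\cdot,s_0)$.

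\begin{lemma}\label{lconv}
If $|t_j|\le j/4$, then $\Omega_j^c-t_j\ve\to F\times\R$. If hyperplanes $\Pi_j$ converge to a hyperplane $\Pi$ transversal to $\ve$, then $(\Omega_j^c-t_j\ve)\cap\Pi_j\to(F\times\R)\cap\Pi$.
\end{lemma}

\begin{proof}
Fix $\rho>0$. Let $X=(x,t)\notin\Omega_j$, with $x$ bounded and $|t|\le j/3$. Consider the set of $y$ whose ray $z\mapsto(zy/R,z)$ meets $B_\rho(X)\setminus\Omega_j$. By \eqref{dens} it has measure at least $c\rho^N$, and it is disjoint from $D(z_j+j/2)$. By \eqref{drop}, for large $j$ it contains a point outside $D(z_j-j/2)$. Throughout the slab, the ray of this point misses $\Omega_j$ and stays within $\rho+C/j$ of $\{x\}\times\R$. Both assertions follow.
\end{proof}

In the limit, \eqref{dens} gives
\begin{equation}\label{densF}
|F\cap B_\rho(x)|\ge c\rho^{n+1}\quad\text{for }x\in F.
\end{equation}
Let $\cN\subset\partial O\times\mS^n$ be the closure of the set of pairs $(x,v)$ such that $B_\rho(x-\rho v)\subset O$ for some $\rho>0$. We regard $\mS^n$ as the equator of $\mS^N$. Passing inscribed balls to the limit by Lemma \ref{lconv}, we obtain the following.

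\begin{lemma}\label{lball}
Suppose $X_j=(x_j,t_j)\in M_j$, $|t_j|\le j/4$, $\mu(X_j)\le A$ and $(x_j,\nu(X_j))\to(x,v)$ along a subsequence. Then $(x,v)\in\cN$ and $B_{1/A}(x-v/A)\subset O$.
\end{lemma}

Our next aim is to show that the fibres of $\cN$ are small. The main step does not involve the equation.

\begin{proposition}\label{pgeo}
Let $K_j\subset\R^{n+1}$ be compact domains with smooth boundaries $\Sigma_j$. Let $\ka_1\ge\dots\ge\ka_n$ be the principal curvatures of $\Sigma_j$, and put $\Lambda=1+\max_{i\ge k}|\ka_i|$. Assume that for some $\beta>0$
\begin{equation}\label{hyp}
\int_{\Sigma_j}\Lambda^\beta\prod_{i=1}^n(\Lambda+|\ka_i|)\le C.
\end{equation}
Fix $x_0\in\R^{n+1}$. Then the set of all limits $\lim_{j\to\infty}\nu(x_j)$, taken along the full sequence with $x_j\in\Sigma_j$ and $x_j\to x_0$, is contained in a finite union of $k$-dimensional linear subspaces.
\end{proposition}

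\begin{proof}
In Steps 1--4 we omit the index $j$. All constants are uniform in $j$.

\emph{Step 1. Counting critical points.} Call $x\in K$ a \emph{foot} of $a\in\R^{n+1}$ if $x=a$, or if $x\in\Sigma$ and $a=x+\tau\nu(x)$ with $\tau>0$. For $0<s\le1$, call a foot of the second kind \emph{$s$-bad} if $\tau\le s$ and $\Lambda(x)\ge1/(2s)$. Let $m_s(a)$ be the number of $s$-bad feet of $a$. By the area formula and \eqref{hyp},
\begin{equation}\label{bad}
\int m_s(a)\,da=\int_{\{\Lambda\ge1/(2s)\}}\int_0^s\prod_i|1+\tau\ka_i|\,d\tau\le Cs^{n+1+\beta}.
\end{equation}

For almost every $a$, the function $|\cdot-a|^2$ is a Morse function on the manifold with boundary $K$. Its sublevel sets change their homotopy type only at the feet of $a$; see \cite{Bra}. At each foot one cell is attached, whose dimension is the number of $i$ with $1+\tau\ka_i<0$ (it is $0$ if $x=a$). In $B_s(a)$, only $s$-bad feet give cells of positive dimension. In a connected complex the number of $0$-cells exceeds the number of $1$-cells by at most one. So for almost every $a$, each component $U$ of $K\cap B_s(a)$ is of one of two kinds.
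\begin{enumerate}
\item[(a)] $U$ contains exactly one foot. This foot is the point of $U$ nearest to $a$, and all the sets $U\cap\overline B_{s'}(a)$, $s'<s$, are connected.
\item[(b)] The number of feet in $U$ is at most three times the number of $s$-bad feet in $U$.
\end{enumerate}

\emph{Step 2. An inner distance.} Let $d(x,y)\in[|x-y|,\infty]$ be the infimum of the diameters of paths from $x$ to $y$ in $K$. We claim that for some $\rho_0>0$,
\begin{equation}\label{inner}
d(x,y)\le\rho_0\quad\Longrightarrow\quad d(x,y)\le2|x-y|.
\end{equation}
Put $\rho=d(x,y)$ and $s=4\rho$. If $\rho$ is small, \eqref{bad} provides a generic point $a$ within $\rho/8$ of $(x+y)/2$ with $m_s(a)=0$. The points $x,y$ lie in one component of $K\cap B_s(a)$, which is of kind (a). So they are joined in $K$ within distance $|x-y|/2+\rho/8$ of $a$. Thus $\rho\le|x-y|+\rho/4$, which proves \eqref{inner}.

\emph{Step 3. Almost convexity.} Fix $\alpha>0$ with $(1-2\alpha)(n+1+\beta)>(1+\alpha)(n+1)$. We claim that if $\rho=d(x,y)$ is small and $w$ lies on the segment $[x,y]$, then there is $w'\in K$ with
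\begin{equation}\label{conv}
|w'-w|\le8\rho^{1+\alpha},\qquad d(x,w')\le10\rho.
\end{equation}

Put $\eps=\rho^{1+\alpha}$, $l=\rho^{-2\alpha}$ and $s=8l\rho$, so that $s^{n+1+\beta}=o(\eps^{n+1})$. Let $U$ be the component of $K\cap B_{5\rho}(x)$ containing $x$ and $y$. We may assume that $B_\eps(w)$ misses $U$. Every $a\in B_\eps(w)$ has a nearest point $b$ in $U$, and $a=b+\tau\nu(b)$ with $0<\tau\le2\rho$. To each such pair $(b,\tau)$ we associate the more distant centre $a'=b+l\tau\nu(b)$. Note that $U\subset B_s(a')$ and that $b$ is a foot of $a'$.

By \eqref{bad}, the pairs with $\Lambda(b)\ge1/(2s)$ account for a set of points $a$ of measure at most $Cs^{n+1+\beta}$. For the other pairs,
$$0<1+\tau\ka_i\le2(1+l\tau\ka_i).$$
So the Jacobian of $(b,\tau)\mapsto a$ is at most $2^n$ times that of $(b,\tau)\mapsto a'$. Among these pairs, consider those for which the component of $K\cap B_s(a')$ containing $U$ is not of kind (a). By the area formula, (b) and \eqref{bad}, they too account for a set of points $a$ of measure at most $Cs^{n+1+\beta}$.

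These two sets do not cover $B_\eps(w)$. Hence there is a pair for which $b$ is the point of $U$ nearest to $a'$. For $q=x$ and $q=y$ we then have
$$2l\la q-b,a-b\ra\le|q-b|^2\le100\rho^2.$$
Taking a convex combination gives $\tau^2-\eps\tau\le\la w-b,a-b\ra\le50\eps^2$. Since $|w-b|^2\le2\la w-b,a-b\ra-\tau^2+\eps^2$ and $|w-b|\le\tau+\eps$, the two cases $\tau\ge7\eps$ and $\tau\le7\eps$ both give $|w-b|\le8\eps$. So $w'=b$ satisfies \eqref{conv}.

\emph{Step 4. A support inequality.} There is $\rho_1\in(0,\rho_0)$ such that
\begin{equation}\label{supp}
\la y-x,\nu(x)\ra\le C|y-x|^{1+\alpha}\quad\text{if }x\in\Sigma,\ y\in K,\ d(x,y)\le\rho_1.
\end{equation}
Indeed, put $y_0=y$, and let $y_{i+1}$ be the point given by \eqref{conv} for the midpoint of $[x,y_i]$. By \eqref{inner} and induction, $d(x,y_i)\le2|y_i-x|$ and $|y_{i+1}-x|/|y_i-x|\in[\frac14,\frac34]$. Consecutive unit vectors $(y_i-x)/|y_i-x|$ differ by at most $C|y_i-x|^\alpha$. They therefore converge, and their limit $\xi$ satisfies $\la\xi,\nu(x)\ra\le0$ because $\Sigma$ is smooth. Summing the differences gives \eqref{supp}.

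\emph{Step 5. Passing to the limit.} Take $x_0=0$. Consider the components of $K_j\cap B_{\rho_1/2}$ which meet $B_{\rho_1/8}$. Each contains a foot of every $a\in B_{\rho_1/8}$. By the area formula and \eqref{hyp}, their number is bounded. Pass to a subsequence along which their closures converge to finitely many compact sets. By \eqref{supp}, for every limit normal $v$ one of these sets, $S=\lim\overline U_j$, contains $0$ and satisfies
$$\la y,v\ra\le C|y|^{1+\alpha}\quad\text{for all }y\in S.$$
It remains to show that, for a given $S$, this cannot hold for $k+1$ linearly independent vectors $v$. Suppose that it does.

By \eqref{inner} and \eqref{conv}, every limit of $S/\rho$ as $\rho\to0$ is convex. The tangent cone at $0$ of such a limit is again such a limit. So we can choose $\rho\to0$ and $j=j(\rho)$ such that $\overline U_j/\rho$ converges to a closed convex cone $S_0$. This cone lies in $k+1$ half-spaces with independent normals. Hence its largest linear subspace $E$ has dimension at most $n-k$. The convex functions
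$$\phi_\rho(a)=\tfrac12|a|^2-\tfrac12\dist(a,U_j/\rho)^2$$
converge locally uniformly to the corresponding function $\phi_0$ for $S_0$. The cone $S_0\cap E^\perp$ contains no line, so its polar cone has interior in $E^\perp$. Thus there is an open cone on which the nearest point map $D\phi_0$ is the orthogonal projection onto $E$. There $\Delta\phi_0\le n-k$.

On the other hand, at almost every $a\in B_1$ the matrix $D^2\phi_\rho$ is either the identity or has the eigenvalues $0$ and $(1+\tau\ka_i)^{-1}$. Here $\tau\le2\rho$ and $\ka_i$ belong to the point of $U_j$ nearest to $\rho a$. Fix $A\ge2$ and use \eqref{bad} with $s=A\rho$. Outside a subset of $B_1$ whose measure tends to zero, $\tau|\ka_i|\le1/A$ for all $i\ge k$. Letting $\rho\to0$ and then $A\to\infty$, we get $\Delta\phi_0\ge n-k+1$ in $B_1$ in the sense of distributions. This is a contradiction.
\end{proof}

We apply the proposition to hyperplane sections of $\Omega_j$. This recovers the dimension that was added in Section 3.

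\begin{corollary}\label{cfib}
For each $x\in\partial O$, the fibre $\{v:(x,v)\in\cN\}$ is contained in a finite union of $k$-dimensional linear subspaces.
\end{corollary}

\begin{proof}
Put $\beta=\min\{1,p-(n-k-1)\}>0$. Consider the hyperplanes $\la(x,t),\xi\ra=\tau$ with $\xi\in\mS^N$, $\la\xi,\ve\ra\ge\frac12$ and $|\tau|\le j/10$. For large $j$ they meet $M_j$ only in $\{|t|\le j/4\}$, and almost all of them do so transversally.

Let $\theta$ be the angle between $\xi$ and $\nu$. The second fundamental form of the section is the restriction of $h/\sin\theta$. By eigenvalue interlacing and Lemma \ref{lalg}(i), the integrand of \eqref{hyp} for the section is at most $C(\sin\theta)^{-n-\beta}J$, where in terms of the curvatures of $M_j$
$$J=(1+\ka_k)^{n-k+1+\beta}\prod_{i<k}(1+\ka_i).$$
By Lemma \ref{lalg}(i) and (iii), $J\le C\sum_{l<k}\sigma_l$ where $\ka_k\le1$, and $J\le CV\mu^p$ where $\ka_k\ge1$. Integrate over the section, then in $\tau$ by the coarea formula, and then in $\xi$. Since
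$$\int_{\mS^N}(\sin\theta)^{1-n-\beta}\,d\xi=C\int_0^\pi(\sin\theta)^{1-\beta}\,d\theta<\infty,$$
the result is at most $Cj$ by \eqref{slab}. So for each large $j$ some transversal section $K_j$ of $\overline\Omega_j$ satisfies \eqref{hyp}.

After vertical translations and passage to a subsequence, the hyperplanes converge to a hyperplane $\Pi$ transversal to $\ve$. We identify them with $\Pi$ by isometries tending to the identity. Let $x\in\partial O$ and $B_\rho(x-\rho v)\subset O$. Let $\hat x\in\Pi$ be the point over $x$, and let $\hat v$ be the normalized orthogonal projection of $v$ to the direction space of $\Pi$. A small closed ball in $\Pi$ with outer normal $\hat v$ at $\hat x$ meets $F\times\R$ only at $\hat x$. By Lemma \ref{lconv}, the points of $\partial K_j$ nearest to its centre converge to $\hat x$, and their normals converge to $\hat v$.

The set of pairs that are such limits is closed. So it contains $(\hat x,\hat v)$ for every $(x,v)\in\cN$. The projection used above is a linear isomorphism on $\R^{n+1}$, and the corollary follows from Proposition \ref{pgeo}.
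\end{proof}

\section{The $C^2$ estimates and proof of the existence theorem}
Put $\delta=1/(4k)$ and $A=2C_0/c_0$, with the constants of Lemma \ref{lalg}. The following function takes the place of the support function.

\begin{lemma}\label{lpsi}
There are a smooth function $\psi(x,v)$ on $\R^{n+1}\times\R^{N+1}$ and a neighbourhood $\cU$ of $\cN$ in $\R^{n+1}\times\mS^N$ with the following properties. The function $\psi$ is convex in $v$, $|D_v\psi|\le\delta$, and
\begin{equation}\label{psi}
\sum_{i=1}^kD_v^2\psi(e_i,e_i)>A
\end{equation}
whenever $(x,v)\in\cU$ and $v,e_1,\dots,e_k$ are orthonormal.
\end{lemma}

\begin{proof}
Fix $x\in\partial O$. Let $E_1,\dots,E_m$ be the subspaces given by Corollary \ref{cfib}, and let $\pi_l$ be the orthogonal projection of $\R^{N+1}$ onto $E_l^\perp$. The function
$$\psi_x(v)=\frac\delta m\sum_{l=1}^m\sqrt{\eps^2+|\pi_lv|^2}$$
is convex and has gradient at most $\delta$. At $v\in E_l$ its Hessian is at least $\frac\delta{m\eps}\pi_l$. Since $\dim E_l=k$, for orthonormal $v,e_1,\dots,e_k$ with $v\in E_l$ we have $\sum_i|\pi_le_i|^2\ge1$. So for small $\eps$, $\psi_x$ satisfies \eqref{psi} on the fibre over $x$. As $\cN$ is compact, it does so on all nearby fibres. Patch finitely many of these functions by a partition of unity in $x$. Then \eqref{psi} holds on $\cN$, and hence near $\cN$.
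\end{proof}

\begin{lemma}\label{lC2}
There is a constant $\mu_1$ such that
$$\big|M_j\cap\{|t|\le j/8\}\cap\{\mu>\mu_1\}\big|=o(j)\quad\text{as }j\to\infty.$$
\end{lemma}

\begin{proof}
On $M_j$ consider
$$Q=\log\mu+\varphi,\qquad\varphi=\psi(x,\nu)+\tfrac B2|x|^2.$$
Let $\chi$ be the indicator function of the set where $(x,\nu)\notin\cU$. We compute $L\psi$ by the chain rule, using \eqref{LX} and $\nabla_i\nu=\ka_ie_i$. The mixed second derivatives contribute at most $C\sum T^{ii}|\ka_i|\le\delta V+C\cT$. By Lemma \ref{lalg}(iii) and Lemma \ref{lpsi},
$$L\psi\ge\sum_iT^{ii}\ka_i^2D_v^2\psi(e_i,e_i)-2\delta V-C\cT\ge2C_0W(1-\chi)-2\delta V-C\cT.$$
By \eqref{Lx} we can fix $B$ so that
$$L\varphi\ge2C_0W(1-\chi)-2\delta V-C.$$

Let $I=\{i:\ka_i<-\mu\}$. Lemma \ref{lmu} gives, almost everywhere,
$$L\log\mu\ge-V+kg\mu-C-\sum_{i\in I}T^{ii}(\nabla_i\log\mu)^2.$$
If $\mu$ is large and $i\in I$, then $|\varphi_i|\le\delta|\ka_i|+C\le2\delta|\ka_i|$. So the last sum is at most $2|\nabla Q|_T^2+8\delta^2V\le2|\nabla Q|_T^2+\delta V$. Since $(1+3\delta)(k-1)\le k-\frac14$, Lemma \ref{lalg}(iv) yields for large $\mu$
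$$LQ+2|\nabla Q|_T^2\ge\tfrac14g\mu-C-2C_0W\chi\ge1-CV\chi.$$

Put $w=e^{2Q}$, which is comparable to $\mu^2$. For a large constant $w_0$, the semiconvex function $(w-w_0)_+$ satisfies
$$L(w-w_0)_+\ge2w\mathbf 1_{\{w>w_0\}}-CV\mu^2\chi.$$
Test this with $\eta(t/j)$, where $0\le\eta\le1$ is smooth, equals $1$ on $[-\frac18,\frac18]$ and is supported in $[-\frac14,\frac14]$. Since $|L\eta(t/j)|\le C\cT/j$, we obtain
$$\int_{\{|t|\le j/8,\,w>w_0\}}w\le C\int_{\{|t|\le j/4\}}V\mu^2\chi+\frac Cj\int_{\{|t|\le j/4\}}\cT\mu^2.$$
By Lemma \ref{lball}, the infimum of $\mu$ over $\{\chi=1,\ |t|\le j/4\}$ tends to infinity. As $p>2$, \eqref{slab} shows that the right side is $o(j)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1}]
Call a point of $M_j$ \emph{good} if $\mu\le\mu_1$ there, and put $r_0=1/\mu_1$.

\emph{Step 1. Interior balls.} Let $x\in\partial O$ and $\rho>0$. By Lemma \ref{lconv} and \eqref{dens}, both $\Omega_j$ and its complement occupy a definite volume in each cylinder $B_\rho(x)\times[t,t+1]$ with $|t|\le j/8$, once $j$ is large. By the relative isoperimetric inequality, $M_j$ has area at least $c(x,\rho)j$ in $B_\rho(x)\times[-j/8,j/8]$. By Lemma \ref{lC2} this region contains a good point. Apply Lemma \ref{lball} and let $\rho\to0$. We find a unit vector $v(x)$ with $B_{r_0}(x-r_0v(x))\subset O$.

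\emph{Step 2. The boundary is $C^{1,1}$.} Let $\phi$ be smooth, with $\phi\ge0$ on $F$ near $x\in\partial O$, $\phi(x)=0$ and $D\phi(x)\ne0$. The function $\phi(y)+|y-x|^4+t^4$ has local minima on $\Omega_j^c$ at points of $M_j$ converging to $(x,0)$. By the comparison principle, the curvatures of $\partial\{\phi<0\}$ at $x$ satisfy
\begin{equation}\label{sub}
\ka\in\Gamma_k,\qquad\sigma_k(\ka)\ge f_0(x).
\end{equation}

Suppose that two different interior balls of radius $r_0$ touch $\partial O$ at $x$. Their normals are not opposite, by \eqref{densF}. Let $\phi_1,\phi_2$ be their signed distance functions. Then $\phi=\phi_1+\phi_2-a(\phi_1-\phi_2)^2$ is allowed in \eqref{sub}. For large $a$ its level set has negative mean curvature at $x$, a contradiction. So $v(x)$ is unique, and therefore continuous.

The interior balls at nearby points $x',x''\in\partial O$ now give $\la x'-x'',v(x)\ra=o(|x'-x''|)$ as $x',x''\to x$. So near $x$ the set $\partial O$ lies in a Lipschitz graph over $v(x)^\perp$. Each side of this graph lies entirely in $O$ or entirely in $F$. The lower side is in $O$, and by \eqref{densF} the upper side is in $F$. Thus $O$ is locally the subgraph of a Lipschitz function $\omega$, which is semiconvex by Step 1.

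By \eqref{sub}, $\omega$ is a viscosity supersolution of the minimal surface equation. A semiconvex supersolution of a uniformly elliptic equation is $C^{1,1}$, by \cite[Lemma 3.3]{CC}. So $\partial O$ is $C^{1,1}$, and it satisfies \eqref{sub} at each point of twice differentiability.

\emph{Step 3. The reverse inequality.} Let $x$ be such a point. By Lemma \ref{lC2} we can translate $M_j$ vertically, by at most $j/8$, so that the points of $M_j\cap\{|t|\le1\}$ which are not good have area tending to zero. Near $(x,0)$ write $\partial O\times\R$ as the graph of $\omega(y)$, $y\in B_\rho\subset\R^N$, over its tangent plane. Take $\rho$ small, so that $|\omega|<\rho/4$.

For large $j$ the set $B_\rho\times(-\rho,-\rho/2)$ lies in $\Omega_j$. By Lemma \ref{lball}, the set $B_\rho\times(\rho/2,\rho)$ contains no good point. So the area of $M_j$ in the latter set tends to zero. By \eqref{dens} and the relative isoperimetric inequality, so does the volume of $\Omega_j$ in it. Hence the good points in $B_\rho\times(-\rho,\rho)$ project onto a set $E_j$ with $|B_\rho\setminus E_j|\to0$.

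Let $\omega_j$ be the supremum over $B_\rho$ of the upper hemispheres of the inscribed balls of radius $r_0$ at these good points. By Lemma \ref{lball} and the continuity of $v$, their normals are close to $v(x)$. So the $\omega_j$ are uniformly Lipschitz and uniformly semiconvex. No point of $M_j$ lies inside an inscribed ball, so the graph of $\omega_j$ over $E_j$ consists of the good points. In particular $\omega_j\to\omega$ uniformly. At almost every point of $E_j$, the second order jets of $\omega_j$ and of $M_j$ agree.

Let $\phi$ be the second order Taylor polynomial of $\omega$ at $0$ plus $\eps|y|^2$. For small $\eps'>0$, consider the points near $0$ at which $\omega_j-\phi-\la b,y\ra$ has a local maximum for some $|b|\le\eps'$. By Jensen's lemma \cite[Lemma A.3 and its proof]{CIL}, for large $j$ they form a set of measure at least $c(\eps')^N$, with $c$ independent of $j$. This set therefore meets $E_j$ in positive measure. So $M_j$ is touched from outside, to second order, by a translate of the graph of $\phi+\la b,y\ra$. Let $j\to\infty$, then $\eps'\to0$, and then $\eps\to0$. Since $\ka\in\Gamma_k$ at $x$, the comparison principle gives $\sigma_k(\ka)\le f_0(x)$.

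\emph{Step 4. Conclusion.} Now $\partial O$ is $C^{1,1}$ and satisfies $\sigma_k=f_0$ almost everywhere, with $\ka$ in a compact subset of $\Gamma_k$. Replace $\sigma_k^{1/k}$ by the infimum of its tangent planes at the matrices with eigenvalues in this compact set. Then $-\omega$ is a viscosity solution of a concave uniformly elliptic equation with Lipschitz coefficients. By \cite[Theorems 6.6 and 8.1]{CC} it is $C^{2,\alpha}$, and by Schauder theory it is smooth.

Let $\Omega$ be the component of $s_0^{-1}O$ containing $B_{r/2}$. Its boundary is connected, since a bounded component of the complement would produce a point of negative mean curvature. On $\partial\Omega$ we have
$$\sigma_k=f(x)\,\zeta\big(s_0\sqrt{1+|x|^2}\big).$$
The right side is at most $f$, and it equals $f$ on $\overline B_{r_2}$. Comparison with the dilates in \eqref{ext} gives first $\Omega\subset D_2$ and then $D_1\subset\Omega$. So $\partial\Omega$ is a smooth solution between the barriers.
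\end{proof}

\section{The nonexistence results}
Let $k\ge2$ and $q=n-k-2\ge4$. We construct a closed solution with one conical point, and choose $f$ so that every solution between the barriers must coincide with it.

Let $\lambda(t)=(1,\dots,1,-t,\dots,-t)\in\R^{n-1}$, with $k+1$ entries $1$ and $q$ entries $-t$. Put
$$P(t)=\sigma_k(\lambda(t))=\sum_i\binom qi\binom{k+1}{k-i}(-t)^i,\qquad P_1(t)=\sigma_{k-1}(\lambda(t)).$$
Comparing coefficients gives
\begin{equation}\label{ode}
t(1+t)P''+\big(2-(k+q-1)t\big)P'+kqP=0,\qquad(q+2)P_1=kP-(1+t)P'.
\end{equation}
Since $\lambda(0)\in\Gamma_k$, the roots of $P$ are real by the hyperbolicity of $\sigma_k$. They are positive, and by \eqref{ode} they are simple. Call them $t_0<t_1<\cdots$, and write $P=P(0)\prod_{i=0}^{k-1}(1-\tau_it)$ with $\tau_0=1/t_0$ and $\tau_i\ge0$. Then
\begin{equation}\label{frac}
(q+2)t_0\frac{P_1}P=\frac{1+t_0}{1-t/t_0}+\cR(t),\qquad\cR(t)=t_0\sum_{i\ge1}\frac{1+\tau_i}{1-\tau_it}.
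\end{equation}
So $\cR$ is positive and nondecreasing on $[0,t_1)$, and the first positive zero $t_*$ of $P_1$ lies in $(t_0,t_1)$. We have $\lambda(t)\in\Gamma_{k-1}$ for $0\le t<t_*$, and $\lambda(t)\notin\overline\Gamma_{k-1}$ for $t>t_*$.

Expanding \eqref{frac} at $t_0$ by means of \eqref{ode} gives the first formula below. The second follows from $\cR(t_0)\ge\cR(0)=\frac12(q+2)kt_0-1-t_0$:
\begin{equation}\label{R0}
\cR_0:=\cR(t_0)=1+\tfrac12(k-q-1)t_0,\qquad t_0\le\frac4{(q+1)k+q-1}.
\end{equation}

Write $x=(x',x'')\in\R^{q+1}\times\R^{k+2}$, $a=t_0|x'|^2$ and $b=|x''|^2$. For a domain $\{b<b(a)\}$ put $s=db/da$ and $w=b/a$ on its boundary, and let a dot denote $2a\,d/da$. Then $\dot w=2(s-w)$, and the principal curvatures are
\begin{equation}\label{rot}
(b+t_0s^2a)^{-1/2}\big(\lambda(t_0s),\gamma\big),\qquad\gamma=t_0\frac{s^2-ws-w\dot s}{w+t_0s^2}.
\end{equation}
Thus $\sigma_k$ is a positive multiple of $P(t_0s)+\gamma P_1(t_0s)$. It vanishes on the cone $\{a=b\}$.

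\begin{lemma}\label{lfol}
There are $\theta_\pm>0$ such that, away from the origin, the level sets of
$$\Psi_+=(b-a)(b+\theta_+a)^{\theta_+},\qquad\Psi_-=(b-a)a^{\theta_-}$$
have the following properties. Those of $\Psi_+$ have $\ka\in\Gamma_k$ in $\{b>a\}$. Those of $\Psi_-$ have $\ka\notin\overline\Gamma_k$ in $\{b<a\}$. In both cases $\partial_w\sigma_k>0$ on $\{a=b\}$.
\end{lemma}

\begin{proof}
In both cases $s$ will be a function of $w$ with $s(1)=1$ and $s'<0$. Since $P$ has a simple zero at $t_0$, it suffices to prove $-\gamma P_1/P<1$ on the relevant side, including the limit at $w=1$. On the axes the formulas below hold by continuity.

For $\Psi_+$ put $\theta=\theta_+\in(0,1]$ and $v=1/w\in[0,1]$. Then $s=1-\theta(1-v)$. By \eqref{frac}, \eqref{rot} and $\cR(t_0s)\le\cR_0$,
$$-\gamma\frac{P_1}P\le\frac{(1+\theta v)(1-\theta+3\theta v)}{(q+2)(1+t_0s^2v)}\Big(\frac{1+t_0}\theta+\cR_0(1-v)\Big).$$
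As $q+2\ge6$, it is enough to show that
$$\Delta_\theta(v)=6(1+t_0s^2v)-(1+\theta v)(1-\theta+3\theta v)\Big(\frac{1+t_0}\theta+\cR_0(1-v)\Big)$$
is positive on $[0,1]$. We have
$$\Delta_1(v)=3(1-v)\big[2+v-t_0v(1+2v)-\cR_0v(1+v)\big].$$
The bracket is concave and equals $2$ at $v=0$. At $v=1$ it equals $1-(k-q+2)t_0$, which is positive by \eqref{R0}. So $\Delta_1>0$ on $[0,1)$ and $\Delta_1'(1)<0$. Also $\Delta_\theta(1)=(1+t_0)(3-2\theta-\theta^{-1})>0$ for $\frac12<\theta<1$. Hence $\Delta_\theta>0$ on $[0,1]$ for $\theta$ slightly less than $1$.

For $\Psi_-$ define $\theta=\theta_-$ by $\theta^{-1}=\cR_0+2t_0=1+\frac12(k-q+3)t_0$. We claim that
\begin{equation}\label{theta}
2\theta+\theta^{-1}<q-1.
\end{equation}
If $q<k+3$, then \eqref{R0} gives $\frac12<\theta<1$, and \eqref{theta} holds. If $q\ge k+3\ge5$, then \eqref{R0} gives $1\ge\theta^{-1}\ge\frac{q+11}{3q+1}$. So $2\theta+\theta^{-1}\le\frac{3q+1}8+1<q-1$.

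Put $v=1-w\in[0,1]$. Then $s=1+\theta v$. If $t_0s>t_*$, then $\ka\notin\overline\Gamma_k$ and there is nothing to prove. Otherwise $\cR(t_0s)\ge\cR_0$, and
$$-\gamma\frac{P_1}P\le\frac{(1+\theta)(1+2\theta-\theta v)}{(q+2)\theta}\cdot\frac{1+t_0-\theta\cR_0v}{w+t_0s^2}.$$
The first factor lies in $(0,1)$ by \eqref{theta}. The second is at most $1$, because $w+t_0s^2\ge1+t_0-(1-2\theta t_0)v$ and $1-2\theta t_0=\theta\cR_0$.
\end{proof}

\begin{lemma}\label{lloc}
In a punctured neighbourhood of the origin there is a smooth $k$-convex hypersurface $\Sigma$ with $\sigma_k=1$ whose tangent cone at $0$ is $\{a=b\}$. Near $0$ there are also defining functions $\widehat\Psi_+$ and $\widehat\Psi_-$ of $\Sigma$, tending to zero at the origin, with the following properties.
\begin{enumerate}
\item[(i)] $\widehat\Psi_+$ is smooth away from $0$. On $\{\widehat\Psi_+\ge0\}$ its radial derivative is positive. On $\{\widehat\Psi_+>0\}$ its level sets are $k$-convex with $\sigma_k>1$.
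\item[(ii)] On $\{\widehat\Psi_+<0\}$ the function $\widehat\Psi_-$ is smooth and negative and has no critical points. At each point there, its level set has $\ka\notin\Gamma_k$ or $\sigma_k<1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\varrho=(a+b)^{k/2}$. By \eqref{rot}, the equation $\sigma_k=1$ is the autonomous system
$$\dot w=2(s-w),\qquad P(t_0s)+\gamma P_1(t_0s)=\varrho\Big(\frac{w+t_0s^2}{1+w}\Big)^{k/2},\qquad\dot\varrho=k\varrho\frac{1+s}{1+w}.$$
The second equation can be solved smoothly for $\dot s$ near the equilibrium $(w,s,\varrho)=(1,1,0)$. Its linearization is
$$\dot s=-(q+1)(s-1)-(w-1)-c\varrho,\qquad c>0.$$
So the system has two stable eigenvalues and the eigenvalue $k$. The unstable manifold is a smooth curve $(w(\varrho),s(\varrho))$, and the eigenvector shows that $w'(0)<0$. Let $\Sigma=\{b=w(\varrho)a\}$.

Write $\Psi_\pm=(a+b)^{1+\theta_\pm}\psi_\pm(w)$, and set
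$$\widehat\Psi_\pm=(a+b)^{1+\theta_\pm}\big(\psi_\pm(w)-\psi_\pm(w(\varrho))\big).$$
The function $-\psi_+(w(\varrho))$ has positive derivative at $0$, which gives the statement on the radial derivative. The shape operators of the level sets, multiplied by $(a+b)^{1/2}$, are smooth functions of $x/|x|$ and $\varrho$. At $\varrho=0$ they reduce to those of $\Psi_\pm$. So for directions away from the cone, (i) and (ii) follow from Lemma \ref{lfol} by compactness. Near the cone, $\ka\in\Gamma_{k-1}$. There $\varrho(\sigma_k-1)$ is a smooth function of $(w,\varrho)$ which vanishes on $w=w(\varrho)$ and has positive $w$-derivative. So $\sigma_k-1$ has the sign of $w-w(\varrho)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}]
\emph{Step 1. A closed singular hypersurface.} Let Lemma \ref{lloc} hold on $\overline B_\rho$. Choose $\eps>0$ so that on the compact set $\{\rho/2\le|x|\le\rho,\ \widehat\Psi_+\ge-\eps\}$ the function $\widehat\Psi_+$ has $k$-convex level sets and positive radial derivative. For large $A$, the Hessian of $e^{A\widehat\Psi_+}$ has eigenvalues in $\Gamma_{k+1}\subset\R^{n+1}$ on this set.

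Let $\vartheta$ be smooth, convex and nondecreasing, equal to the identity on a neighbourhood of $[0,\infty)$, and constant below $e^{-A\eps}-1$. Let $\chi$ be smooth and convex, with $\chi=0$ on $[0,\rho^2/4]$, $\chi'>0$ beyond $\rho^2/4$, and $\chi(\rho^2)=3$. On $\overline B_\rho$ put
$$\Psi_1=\vartheta\big(e^{A\widehat\Psi_+}-1\big)+\chi(|x|^2),\qquad\Omega_0=\{\Psi_1<0\}.$$
For $|x|>\rho/2$, $\Psi_1$ has positive radial derivative and its Hessian has eigenvalues in $\Gamma_{k+1}$. So its level sets are $k$-convex there. It follows that $\Omega_0$ is a connected open set whose boundary is smooth and $k$-convex except at the conical point $0$. The level sets $\{\Psi_1=\tau\}$, $0<\tau\le1$, are smooth closed $k$-convex radial graphs. Together with the outward dilates of $\{\Psi_1=1\}$ they fill $\R^{n+1}\setminus\overline\Omega_0$. We call them the outer leaves.

Patch $\widehat\Psi_-$ near $0$ with $\Psi_1$ away from $0$. This gives a defining function $\Psi_2$ on $\overline\Omega_0$ which is negative in $\Omega_0$. For small $\eps'>0$ it has no critical points in $\{-\eps'\le\Psi_2<0\}$. We call its level sets there the inner leaves. Choose a nonempty compact connected set $K\subset\Omega_0$ containing $\{\Psi_2\le-\eps'\}$, a point $o\in K$, and radii with $0<r_1<\dist(K,\partial\Omega_0)$ and $\overline\Omega_0\subset B_{r_2}(o)$.

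\emph{Step 2. The choice of $f$.} We claim that there is a smooth $f>0$ on $\R^{n+1}$ such that
\begin{enumerate}
\item[(a)] $f<\sigma_k$ on the outer leaves, and $f<\binom nkr_2^{-k}$ on $\partial B_{r_2}(o)$;
\item[(b)] $f>\sigma_k$ at the points of the inner leaves where $\ka\in\Gamma_k$;
\item[(c)] $f>\binom nkr_1^{-k}$ on $\{\dist(\cdot,K)\le r_1\}$.
\end{enumerate}
These conditions are pointwise and convex in $f$, so it suffices to satisfy them locally. Near $0$ take $f=1$, by Lemma \ref{lloc}. Near any other point of $\partial\Omega_0$ take a smooth extension of $\sigma_k(\partial\Omega_0)$ minus a large multiple of $\Psi_1$. Elsewhere take a large constant in $\Omega_0$ and a small one outside. With $o$ as the centre, $f$ satisfies Assumption \ref{a1} strictly.

\emph{Step 3. Comparison.} Let $\partial\Omega$ be a solution between the barriers. If $\overline\Omega\not\subset\overline\Omega_0$, the last outer leaf meeting $\overline\Omega$ contradicts (a). By (c), no ball of radius $r_1$ centred in $K$ can touch $\partial\Omega$ from inside. Since $K$ is connected and $B_{r_1}(o)\subset\Omega$, we get $K\subset\Omega$. If $\Omega_0\not\subset\Omega$, then at a minimum point of $\Psi_2$ on $\overline\Omega_0\setminus\Omega$ an inner leaf touches $\partial\Omega$ from inside, which contradicts (b). Hence $\Omega_0\subset\Omega\subset\overline\Omega_0$. This is impossible, because $\partial\Omega_0$ is not $C^1$ at the conical point.
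\end{proof}

\textbf{Remark:} For any $2\le k\le n-1$ there is a smooth, strictly star-shaped, $k$-convex domain $\Omega_0$ which is not convex, for example a capped cylinder with a slight waist. Use its dilates as outer leaves, and choose $K$ to contain a point $o$ about which $\Omega_0$ is not star-shaped. Steps 2 and 3 then give an $f$ satisfying Assumption \ref{a1}, with centre $o$, whose only solution between the barriers is $\partial\Omega_0$. This proves the remark after Theorem \ref{t1}.

\begin{thebibliography}{99}
\bibitem{AM} Andersson L., Metzger J., The area of horizons and the trapped region. \emph{Comm. Math. Phys.}, \textbf{290} (2009), 941--972.
\bibitem{ALM} Andrews B., Langford M., McCoy J., Non-collapsing in fully non-linear curvature flows. \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire}, \textbf{30} (2013), 23--32.
\bibitem{BdC} Barbosa J. L. M., do Carmo M., On stability of cones in $\R^{n+1}$ with zero scalar curvature. \emph{Ann. Global Anal. Geom.}, \textbf{28} (2005).
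\bibitem{BS} Barros A., Sousa P., Stability of $r$-minimal cones in $\R^{n+1}$. \emph{J. Geom. Phys.}, \textbf{58} (2008).
\bibitem{Bra} Braess D., Morse-Theorie f\"ur berandete Mannigfaltigkeiten. \emph{Math. Ann.}, \textbf{208} (1974), 133--148.
\bibitem{Br} Brendle S., A sharp bound for the inscribed radius under mean curvature flow. \emph{Invent. Math.}, \textbf{202} (2015), 217--237.
\bibitem{BCD} Brendle S., Choi K., Daskalopoulos P., Asymptotic behavior of flows by powers of the Gaussian curvature. \emph{Acta Math.}, \textbf{219} (2017), 1--16.
\bibitem{BH} Brendle S., Hung P.-K., A sharp inscribed radius estimate for fully nonlinear flows. \emph{Amer. J. Math.}, \textbf{141} (2019), 41--53.
\bibitem{CC} Caffarelli L., Cabr\'e X., \emph{Fully nonlinear elliptic equations}. Colloquium Publications, Vol. 43. Amer. Math. Soc., 1995.
\bibitem{CNS} Caffarelli L., Nirenberg L., Spruck J., Nonlinear second order elliptic equations. IV. Starshaped compact Weingarten hypersurfaces. In \emph{Current topics in partial differential equations}, Kinokuniya, Tokyo, 1986, 1--26.
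\bibitem{CIL} Crandall M., Ishii H., Lions P.-L., User's guide to viscosity solutions of second order partial differential equations. \emph{Bull. Amer. Math. Soc.}, \textbf{27} (1992), 1--67.
\bibitem{De} Delano\"e P., Plongements radiaux $S^n\hookrightarrow\R^{n+1}$ \`a courbure de Gauss positive prescrite. \emph{Ann. Sci. \'Ecole Norm. Sup.}, \textbf{18} (1985), 635--649.
\bibitem{DP} De Philippis G., Paolini E., A short proof of the minimality of Simons cone. \emph{Rend. Semin. Mat. Univ. Padova}, \textbf{121} (2009), 233--241.
\bibitem{DL} Ding S., Li G., A flow method for curvature equations. arXiv preprint, July 2023.
\bibitem{Ei} Eichmair M., The Plateau problem for marginally outer trapped surfaces. \emph{J. Differential Geom.}, \textbf{83} (2009), 551--583.
\bibitem{Ge1} Gerhardt C., Closed Weingarten hypersurfaces in Riemannian manifolds. \emph{J. Differential Geom.}, \textbf{43} (1996), 612--641.
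\bibitem{Ge2} Gerhardt C., Closed hypersurfaces of prescribed mean curvature in locally conformally flat Riemannian manifolds. \emph{J. Differential Geom.}, \textbf{48} (1998), 587--613.
\bibitem{GLL} Guan P., Li J., Li Y., Hypersurfaces of prescribed curvature measure. \emph{Duke Math. J.}, \textbf{161} (2012), 1927--1942.
\bibitem{GRW} Guan P., Ren C., Wang Z., Global $C^2$-estimates for convex solutions of curvature equations. \emph{Comm. Pure Appl. Math.}, \textbf{68} (2015), 1287--1325.
\bibitem{LT} Lin M., Trudinger N. S., On some inequalities for elementary symmetric functions. \emph{Bull. Austral. Math. Soc.}, \textbf{50} (1994), 317--326.
\bibitem{SSY} Schoen R., Simon L., Yau S.-T., Curvature estimates for minimal hypersurfaces. \emph{Acta Math.}, \textbf{134} (1975), 275--288.
\bibitem{Si} Simons J., Minimal varieties in riemannian manifolds. \emph{Ann. of Math. (2)}, \textbf{88} (1968), 62--105.
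\bibitem{TW} Treibergs A. E., Wei S. W., Embedded hyperspheres with prescribed mean curvature. \emph{J. Differential Geom.}, \textbf{18} (1983), 513--521.
\bibitem{Yan} Yan J., Global curvature estimates for $\sigma_k$ curvature equations with $k\ge n/2$. arXiv:2608.25665.
\bibitem{Yang} Yang F., Global curvature estimates for $k$-convex hypersurfaces. arXiv:2609.15858.
\bibitem{Yau} Yau S.-T., Problem section. In \emph{Seminar on Differential Geometry}, Ann. of Math. Stud., Vol. 102. Princeton Univ. Press, 1982, 669--706.
\end{thebibliography}
\end{document}
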